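# Severi varieties and the Galois group of rational curves on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(S,L)$ be a general primitively polarized complex K3 surface of any genus. We prove that the monodromy group of the rational curves in $|L|$ is the full symmetric group, and that the Severi variety of curves of geometric genus $g$ in $|L|$ is irreducible for every $g\ge1$. For $g\ge4$, irreducibility holds on every K3 surface with $\operatorname{Pic}S=\mathbb ZL$.

## 1. Introduction

Let $\mathcal K_p$, $p\ge2$, be the moduli stack of complex K3 surfaces $S$ with a primitive ample line bundle $L$ such that $L^2=2p-2$. Let $V_g(S,L)\subset|L|$ be the locus of integral curves of geometric genus $g$. It has pure dimension $g$, and the Severi variety of curves with $\delta=p-g$ nodes is open in it. For general $(S,L)$ there are $N_p$ rational curves in $|L|$, where $\sum N_pq^p=\prod_{n\ge1}(1-q^n)^{-24}$ is the Yau–Zaslow series.

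The Severi conjecture for K3 surfaces predicts that $V_g(S,L)$ is irreducible for $g\ge1$ and general $(S,L)$. Its analogue for $g=0$ predicts that monodromy over $\mathcal K_p$ is transitive on the rational curves [De], [Ch3]. Ciliberto and Dedieu [CD2] asked whether this monodromy group is always the full symmetric group.

**Previous results.**

- Ciliberto and Dedieu [CD3], improving on Keilen and Kemeny, proved that the Severi variety is irreducible if $\operatorname{Pic}S=\mathbb ZL$, $p\ge11$ and $\delta\le(p+3)/4$.
- For general $(S,L)$, Bruno and Lelli-Chiesa [BLC] proved irreducibility for $g\ge4$, and connectedness of the closure for $g\ge1$. They left $g=1,2,3$ open. In 2023 lectures, Chen announced work in progress with Chang reducing irreducibility to connectedness. (An appendix of [Ni] asserts irreducibility for all $0\le\delta\le p$; as stated, this fails for $\delta=p$.)
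- Transitivity on rational curves was known for $p\le11$, $p\ne10$ [CD1]. The group was known to be symmetric for $p\le4$ [Ha1], [Zh], [Sa].

**Theorem A.** *For every $p\ge2$:*

1. *the universal family of rational curves in $|L|$ with ordered nodes is irreducible;*
2. *the monodromy group of the $N_p$ rational curves is the symmetric group $\mathfrak S_{N_p}$.*

**Theorem B.** *For general $(S,L)\in\mathcal K_p$ and every $1\le g\le p$, the variety $V_g(S,L)$ is irreducible.*

**Theorem C.** *If $\operatorname{Pic}S=\mathbb ZL$ and $4\le g\le p$, then $V_g(S,L)$ is irreducible.*

These results settle the Severi conjecture in the primitive class, Conjectures 1.3 and 1.4 of [Ch3] on universal Severi varieties, and the question of [CD2]. Theorem C replaces the bound of [CD3] by $\delta\le p-4$, under the same hypothesis on the Picard group. We do not treat non-primitive classes.

**Method.** We degenerate to unions of two scrolls [CLM], as Chen did to construct rational curves [Ch1]. The new ingredient is a maximum principle. A certain cross-ratio on the rational curves vanishes along the boundary of the moduli space, and on a boundary component where it vanishes most slowly, its leading coefficient can have no poles. Computing that coefficient, we find that every connected component of the boundary contains curves meeting the double curve at a single point. So the boundary is connected (Theorem 6.2), and we deduce Theorems A and B from this.

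The passage from rational curves to higher genus follows Harris [Ha2], as proposed in [Ch3]. It uses two theorems of Chen, valid for general $(S,L)$:

- **(C1)** Every rational curve in $|L|$ is nodal [Ch2].
- **(C2)** For $g\ge1$, the closure of every component of $V_g$ contains a component of $V_{g-1}$ [Ch3, Theorem 1.1].

For $p\le3$, Theorem A(1) is elementary, because tangency at prescribed points is a linear condition on a plane sextic or a quartic surface. Theorem A(2) is in [Ha1], [Zh]. Theorem B is trivial or concerns a dual variety, except for $(p,g)=(3,1)$, which is in [CD2]. **From now on $p\ge4$.**

## 2. The degeneration

Let $J$ be a smooth curve of genus one and $A$ a line bundle of degree $p+1$ on it. Let $\pi_1,\pi_2:J\to\mathbb P^1$ be double covers, *possibly equal*, with involutions $\iota_i$ and ramification divisors $R_i$.

The ruled surface $Y_i=\mathbb P(\pi_{i*}A)$ contains $J$ as an anticanonical bisection. We call its fibres *rulings*. The tautological bundles glue to an ample line bundle $L$ on $X=Y_1\cup_JY_2$. We have $\omega_X\cong\mathcal O_X$ and $H^0(X,L)=H^0(J,A)$, and $L$ has no higher cohomology. The sheaf
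$$T^1_X=N_{J/Y_1}\otimes N_{J/Y_2}=A^4\otimes\pi_1^*\mathcal O(3-p)\otimes\pi_2^*\mathcal O(3-p)\tag{1}$$
has degree $16$.

**Lemma 2.1.** *Deformations of $(X,L)$ are unobstructed. The locally trivial ones form a smooth subspace with normal space $H^0(T^1_X)$.*

*Proof.* Let $0\to\mathcal O_X\to\mathcal E\to T_X\to0$ be the Atiyah extension of $L$. Since $H^1(T^1_X)=0$, it suffices to show that $H^2(\mathcal E)=\operatorname{Hom}(\mathcal E,\mathcal O_X)^\vee$ vanishes. We have $T_X^\vee=\Omega_X/\text{torsion}$. So a nonzero homomorphism gives either a holomorphic connection on the ample bundle $L|_{Y_i}$ or a nonzero holomorphic one-form on some $Y_i$. Neither exists. ∎

Locally trivial deformations of $(X,L)$ are again pairs of this kind, and these pairs form an irreducible family. The general deformation is a general member of $\mathcal K_p$ [CLM]. To work with varieties rather than stacks, add bases of $H^0(L^m)$ and $H^0(L^{m+1})$ for a fixed large $m$. These form a principal bundle under a connected group. Everything below is equivariant, so we suppress them.

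Blow up the locus of the pairs $(X,L)$ in a neighbourhood of that locus. We obtain a smooth irreducible variety $B$, a smooth irreducible divisor $B_0\subset B$, and a polarized family $\mathcal X\to B$. A point $b\in B_0$ is a pair $(X,L)$ with a divisor $W=\operatorname{div}\phi\in|T^1_X|$. If $\epsilon$ is a local equation of $B_0$, the family has the local form
$$\xi_1\xi_2=\epsilon\,\phi(t,b)\tag{2}$$
along $J$, where $t$ is a coordinate on $J$. For any space over $B$, the subscript $0$ denotes the preimage of $B_0$.

When $\pi_1=\pi_2=\pi$, so that $Y_1=Y_2=Y$, there are explicit deformations
$$\eta^2=G^2+\epsilon F.\tag{3}$$
Here $G\in H^0(-K_Y)$ defines $J$, and $F\in H^0(-2K_Y)$ lifts $\phi$; a lift exists since $H^1(-K_Y)=0$. The rulings of $Y$ induce a genus one fibration $\pi$ on these double covers. All curves in $|L|$ are pulled back from $Y$.

Let $\mathbb P\to B$ be the bundle of linear systems $|L|$. A point of $\mathbb P_0$ is a pair $(b,D)$ with $D\in|A|$. The corresponding curve consists of sections $\sigma_i\subset Y_i$ and some rulings. It contains the ruling of $Y_i$ over $u$ exactly when $D\ge\pi_i^*u$.

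Let $B'\subset B$ be a dense open set parametrizing K3 surfaces on which all curves in $|L|$ are integral; we shrink it freely. Let $Z$ be the normalization of the closure in $\mathbb P$ of the rational curves over $B'$. Let $\hat Z\to Z$ be the normalized graph of the rational map from $Z$ to the space of genus zero stable maps. It is proper and birational. When we use the family of curves over $\hat Z$, we pass to a local finite cover if necessary.

## 3. Limits of rational curves

Fix $b\in B_0$. A point of $J$ is *special* if its orbit under $\langle\iota_1,\iota_2\rangle$ meets $W\cup R_1\cup R_2$. A *chain* is a sequence
$$x_1,\quad x_2=\iota_2x_1,\quad x_3=\iota_1x_2,\quad\dots,\quad x_d\qquad(d\text{ odd}).$$
Such configurations appear in [Ch1].

Let $f:C\to X$ be a point of $\hat Z$ over $(b,D)$. Exactly one component of $C$ maps onto $\sigma_i$, and it does so isomorphically; we also call it $\sigma_i$. Contracting all other components of $C$ gives two lines meeting at a node. We call the fibres of this contraction *clusters*. The fibre over the node is the *bridge*.

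**Lemma 3.1.** *Suppose $D$ is not supported on special points. Then*
$$D=D'+e(x_1+\dots+x_d),\tag{4}$$
*where $D'\ge0$ is supported on special points, $e\ge1$, and $(x_i)$ is a chain of non-special points. The bridge and the two sections form a string $\sigma_1=C_0,C_1,\dots,C_d=\sigma_2$. The node $C_{i-1}\cap C_i$ maps to $x_i$. For $0<i<d$, the curve $C_i$ covers a ruling with degree $e$, totally ramified over $x_i$ and $x_{i+1}$.*

*If $\zeta\zeta'=q_i$ is a local equation of the $i$-th node in the family over $\hat Z$, then $\xi_1,\xi_2$ pull back to $\zeta^e,\zeta'^e$ times units. In particular $q_i^e=\epsilon\cdot$unit.*

*Proof.* The image of a cluster is a point or a connected union of rulings, so it meets $J$ within a single orbit. Let $E$ be a cluster whose image contains a non-special point of $J$.

Take an arc in $\hat Z$ through $f$ with general point over $B'$, and let $n$ be the order of $\epsilon$ on it. Replace the family of curves by its minimal resolution, a smooth surface with reduced central fibre, and replace $E$ by its preimage.

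Near $f(E)$ the space $\mathcal X$ is smooth and $\{\epsilon=0\}$ has normal crossings, with one branch along each ruling. Since $E$ is simply connected, we can number the branches it meets consecutively as $Y^{(k)}$, passing to the universal cover if the rulings form a cycle. The divisor $\sum kY^{(k)}$ has degree $(k-1)-2k+(k+1)=0$ on each ruling. Let $h(v)$ be the coefficient of its pullback along a component $v$ meeting $E$. Then:

- $h$ is harmonic on the dual tree at every component contained in $E$;
- $h(v)=kn$ if $v$ is not contracted and maps into $Y^{(k)}$;
- near $E$, such a $v$ meets $f^{-1}(J)$ only at nodes $v\cap v'$, with contact order $|h(v')-h(v)|$.

In particular $h$ is not constant. A harmonic function on a finite tree with one boundary vertex is constant, so $E$ is the bridge. Thus $h$ is linear along the path from $\sigma_1$ to $\sigma_2$, with some slope $\pm e\ne0$, and is constant on each side branch.

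The side branches are therefore contracted by $f$. The path crosses the rulings in order. Exactly one of its components covers each ruling, and that component meets $J$ at two points with contact order $e$. The contracted components disappear on stabilization. Finally, $d$ is odd because the path starts in $Y_1$ and ends in $Y_2$.

For the last assertion, consider the annulus near the node on a general nearby curve. By (2), $\xi_1$ has no zeros there. On one boundary circle, $\xi_1/\zeta^e$ is bounded above and below and has winding number zero. On the other, its size is comparable to $|\epsilon/q_i^e|$. The means of $\log|\xi_1/\zeta^e|$ on the two circles agree, so $|\epsilon/q_i^e|$ is bounded above and below. By the maximum principle and normality, $\xi_1/\zeta^e$ is a unit. The same holds for $\xi_2/\zeta'^e$. ∎

For fixed $b$ there are countably many choices of $(D',d,e)$, and the condition $D\in|A|$ leaves finitely many choices of $x_1$. So the fibres of $Z$ over $B_0$ are countable, hence finite. After shrinking $B$ around $B_0$, **the map $Z\to B$ is finite.** Since $B$ is smooth, after base change to any smooth irreducible space every component of $Z$ dominates that space.

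Now fix $J$ with an origin. Write $\iota_i(y)=2r_i-y$, let $\ell$ be the sum of a divisor of $A$, and write $W=\sum w_j$. By (1), the boundary data with this $J$ are parametrized by the abelian variety
$$\mathcal A=\Big\{(r_1,r_2,\ell,w_1,\dots,w_{16})\in J^{19}:\ \sum w_j=4\ell-2(p-3)(r_1+r_2)\Big\}.$$
The projection to $(r_1,r_2,w_1,\dots,w_{16})$ is an isogeny onto $J^{18}$.

Special points are the values of the *special functions* $\mathcal A\to J$. These are obtained by applying words in $\iota_1,\iota_2$ to the $w_j$ and to the eight ramification points. Joining $y$ to $\iota_1y$ and $\iota_2y$ arranges them in sixteen *lines*, one through each $w_j$, and eight *half-lines*, each starting at a ramification point.

A *sheet* is an irreducible component of $Z\times_B\mathcal A$.

**Lemma 3.2.** *The image of a sheet in $\mathcal A\times\operatorname{Sym}^{p+1}J$ is parametrized by a connected finite étale cover $\mathcal A'\to\mathcal A$. On it, (4) holds identically, with fixed $d,e$ and a fixed sum $D'$ of special functions. There are integers $c_j$ such that*
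$$4e\,\mathrm dx_1\equiv\sum_j(1-4c_j)\,\mathrm dw_j\pmod{\mathrm dr_1,\mathrm dr_2}.\tag{5}$$

*Proof.* By Lemma 3.1, the image is covered by countably many closed sets, one for each formal expression of $D$. So it lies in one of them. The condition $D\in|A|$ reads $ex_1+\sum c_jw_j=\ell$, up to terms depending only on $r_1,r_2$; here $e=0$ if there is no chain. This gives (5). Since $1-4c_j\ne0$ and the sheet dominates $\mathcal A$, we have $e\neq0$. The condition then defines an étale cover of $\mathcal A$. ∎

We say that a point of $Z_0$ has *type* $(d,e)$ if $\iota_1\iota_2$ has infinite order and (4) holds with non-special $x_i$. The $x_i$ are then distinct, so the type is well defined. By (5), points having a type are dense in every sheet, and hence in $Z_0$. Those on a given sheet all have the type $(d,e)$ of that sheet.

## 4. The maximum principle

Fix $z_0\in Z_0$. Choose two general points on each $\sigma_i$, and extend them to local sections $m_i,m_i'$ of the family of curves over $Z$. On the normalization of a general nearby curve, take a coordinate $\zeta$ with its pole at $m_1$ and its zero at $m_2$. Put
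$$Q=\zeta(m_2')/\zeta(m_1').$$
In every stable limit over $B_0$, a node separates $m_1,m_1'$ from $m_2,m_2'$. Hence $Q$ tends to $0$ along $Z_0$. By normality, $Q$ is holomorphic near $z_0$.

Write $|y-y'|$ for a flat distance on $J$. The symbol $\asymp$ means that a ratio is bounded above and below by positive constants.

**Lemma 4.1.** *At a point $z$ of type $(d,e)$ near $z_0$, the function $Q^e/\epsilon^d$ has a finite nonzero limit $\rho(z)$. Suppose such points tend to $z_0$ along a sheet, and that the limiting chain has $x_1\notin R_1$ and $x_d\notin R_2$. Then*
$$|\rho(z)|\asymp\prod_{i=1}^d\prod_y|x_i-y|^{\Delta(y)},\qquad\Delta=W-2R_1-2R_2+\iota_1D'+\iota_2D'-2D',\tag{6}$$
*where $\Delta(y)$ is the coefficient of $y$ in $\Delta$.*

*Proof.* For general $y\in J$, let $\kappa_i$ be the coordinate on the ruling of $Y_i$ through $y$ with values $0,\infty,1$ at $y,\iota_iy,\sigma_i$. Its differential at $y$ defines a rational section $\mathrm d\kappa_i$ of $N^\vee_{J/Y_i}$, with divisor $\iota_iD-D-2R_i$.

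This formula is clear away from $R_i$. Near $R_i$, write the equation of $J$ as $G=y^2-u$, and let $s$ be the equation of $D$. Then
$$\mathrm d\kappa_i=\frac{s(-y)}{4y^2s(y)}\,\mathrm dG,$$
which confirms it there too.

Thus $\Psi=\phi\,\mathrm d\kappa_1\,\mathrm d\kappa_2$ is a rational function on $J$. With $x_0=\iota_1x_1$ and $x_{d+1}=\iota_2x_d$, its divisor is
$$\operatorname{div}\Psi=\Delta+e(x_0-x_1)+e(x_{d+1}-x_d).$$

Take an arc through $z$ with general point over $B'$, and use Lemma 3.1. Rescale $\zeta$ to functions $\zeta_i$ restricting to coordinates on $C_i$. Normalize them by $\zeta_0(m_1')=\zeta_d(m_2')=1$ and, for $0<i<d$, by $\zeta_i^e=1$ over the point where the ruling meets $\sigma_1\cup\sigma_2$. Writing $\zeta_{i-1}=q_i\zeta_i$, we have $Q=q_1\cdots q_d$.

Comparing leading coefficients in (2) at the $i$-th node gives $q_i^e/\epsilon\to\Psi_i(x_i)$. Here $\Psi_i$ is $\Psi$, multiplied by $\zeta_0^e$ if $i=1$ and by $\zeta_d^{-e}$ if $i=d$; we regard $\zeta_0,\zeta_d$ as functions on $J$ through $\pi_1,\pi_2$. Therefore
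$$\rho(z)=\prod_i\Psi_i(x_i)\ne0.$$

The divisor of $\Psi$, and its value at a fixed general point, vary continuously with $(b,D)$. So $|\Psi(y)|\asymp\prod_{y'}|y-y'|^{\operatorname{ord}_{y'}\Psi}$ uniformly near $z_0$. By hypothesis, $|x_0-x_1|$ and $|x_{d+1}-x_d|$ stay away from zero. We obtain (6) up to the $e$-th power of
$$\prod_{i=2}^d\frac{|x_i-x_0|}{|x_i-x_1|}\cdot\prod_{i=1}^{d-1}\frac{|x_i-x_{d+1}|}{|x_i-x_d|}.$$
The first product is $1$, because the isometry $\iota_1$ permutes $x_2,\dots,x_d$ and exchanges $x_0$ with $x_1$. The second is $1$ for the same reason, using $\iota_2$. ∎

Let $\Omega$ be a connected component of $Z_0$. Only finitely many types occur, since $de\le p+1$. Call a sheet in $\Omega$ *extremal* if its ratio $d/e$ is minimal among all types occurring in $\Omega$.

**Proposition 4.2.** *On an extremal sheet, $d=1$, and $D'$ involves only special functions on the half-lines.*

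*Proof.* By minimality and the first assertion of Lemma 4.1, $Q^e/\epsilon^d$ has no polar divisor near any point of $\Omega$. It is therefore holomorphic, and $\rho$ is locally bounded on the sheet.

Let $y_1,\dots,y_d$ be a chain of special functions with $\iota_1y_1\ne y_1$ and $\iota_2y_d\ne y_d$. By (5), the differential of $x_1-y_1:\mathcal A'\to J$ involves at least fifteen of the $\mathrm dw_j$. So $\{x_1=y_1\}$ is a nonempty divisor. A difference of two special functions involves at most two of the $w_j$. Hence distinct special functions take distinct values at a very general point of this divisor. Near such a point, (6) becomes $|\rho|\asymp|x_1-y_1|^{\sum\Delta(y_i)}$. Therefore
$$\sum_{i=1}^d\Delta(y_i)\ge0.\tag{7}$$

Suppose $d\ge3$. Let $o_0,o_1,\dots$ be a half-line with $\iota_2o_0=o_0$, and put $n_k=D'(o_k)$. Then $\Delta(o_0)=-2+n_1-n_0$, and $\Delta(o_k)=n_{k-1}-2n_k+n_{k+1}$ for $k\ge1$. So
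$$s_k:=\sum_{j\le k}\Delta(o_j)=-2+n_{k+1}-n_k.$$
For $k\ge0$, the points $o_{k+1},\dots,o_{k+d}$ form a chain in one of the two directions, so (7) gives $s_k\le s_{k+d}$. Since $s_k=-2$ for large $k$, we get $s_k\le-2$ for all $k$. But (7) for the folded chain $o_0,o_0,o_1,\dots,o_{d-2}$ gives $s_0+s_{d-2}\ge0$. This is a contradiction, so $d=1$.

Now index the line through $w_j$ by $\mathbb Z$, with $w_j$ at $0$, and let $n_k$ be the coefficients of $D'$ on it. By (7), the integers
$$\Delta(k)=\delta_{k0}+n_{k-1}-2n_k+n_{k+1}$$
are nonnegative. They satisfy $\sum\Delta(k)=1$ and $\sum k\Delta(k)=0$, so $\Delta(k)=\delta_{k0}$. The finitely supported sequence $(n_k)$ then has zero second differences, so it vanishes. ∎

## 5. Removing the half-lines

We now show that any contribution from a half-line could be moved to some $w_j$, which Proposition 4.2 forbids.

**Proposition 5.1.** *On an extremal sheet, $D'=0$. Thus $D=(p+1)x$.*

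*Proof.* Write $D=ex+D'$, and suppose $D'$ involves the half-line of a ramification point $r$. Choose a point $z$ of the sheet with $r_1=r_2$, $w_1=r$, and $w_2,\dots,w_{16}$ general. Write $\pi,\iota,R$ for the common cover, involution and ramification divisor. At $z$, the divisor $D'$ is supported on $R$ and contains $r$. By (5), $x$ is not special.

The non-special part of $D$ at $z$ is $ex$. So every sheet through $z$ has type $(1,e)$ and is extremal. Proposition 4.2 then gives:

$(*)$ *At all points of $Z\times_B\mathcal A$ near $z$ with the same $r_1=r_2$, the divisor is $ex'+D'$, with $x'$ near $x$ and the same $D'$.*

Choose coordinates $(u,y)$ on $Y$ centred at $r$, with $u$ a base coordinate and $G=y^2-u$. Keep $A$ fixed and move $w_1$ to the point $y=w$, moving $w_2$ to compensate. Then (3) is a family over a bidisc with coordinates $(w,\epsilon)$. Let $Z'$ be an irreducible component of the germ at $z$ of the pullback of $Z$. It is finite and surjective over the germ of the bidisc. All components of the curves it parametrizes are rational.

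**Case 1: the general curve of $Z'$ contains a fibre of $\pi$ near $u=0$.** That fibre must be singular. Near $r$ we have $F_y\ne0$. For $\epsilon\neq0$, the singular points of fibres satisfy $G^2+\epsilon F=4yG+\epsilon F_y=0$, or equivalently
$$G=4yF/F_y,\qquad\epsilon=-16y^2F/F_y^2.$$
These equations define a smooth surface germ with coordinates $(y,w)$, finite over the bidisc. Consider the pairs formed by a point of this germ and a curve of $Z'$ containing the fibre through that point. They form a two-dimensional analytic germ, finite over the smooth germ, so they surject onto it.

The smooth germ contains the curve $\{y=w,\ u=w^2,\ \epsilon=0\}$. So some curve of $Z'$ with $\epsilon=0$ and $w\ne0$ contains the ruling through $w_1$. This contradicts $(*)$.

**Case 2: it does not.** Choose an arc $\mathbb D\to Z'$, with parameter $s$, centred at a point with $\epsilon=0$ and $w\ne0$. We may assume that its other points have $\epsilon\neq0$ and no vertical component near $u=0$. For $s\ne0$, the horizontal part of the curve is the double cover (3) of a section $\sigma\subset Y$. We use the following observation.

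$(**)$ *Suppose the limit curve contains no ruling over $u_0$, and that over $u_0$ there is a point of $D$ but no point of $W$. Then $(G^2+\epsilon F)|_\sigma$ has at least two zeros of odd order near $u_0$.*

Indeed, its total number of zeros near $u_0$ is even. Suppose it were the square of a holomorphic function $\eta$. By Rouché's theorem, one of $\eta\pm G$ would have as many zeros as $G|_\sigma$, which has at least one. But $(\eta-G)(\eta+G)=\epsilon F$ has none. This proves $(**)$.

Apply $(**)$ at $\pi(x')$. The horizontal part is then irreducible. Being rational, its normalization has exactly two branch points, both near $\pi(x')$. Over a small disc $U$ around $u=0$, disjoint from $\pi(W)$, it therefore splits into two sections of $\pi$. After base change, let $\Gamma$ be the closure of either family of sections in the threefold (3) over $U\times\mathbb D$. We claim that $\Gamma$ contains no ruling.

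The singularities of this threefold have the form $\xi_1\xi_2=s^n$, so every divisor on it is $\mathbb Q$-Cartier. The vertical vector field $\eta\,\partial_y$ is regular and vanishes only at singular points of fibres. If its flow at a given time moves one smooth point of a fibre, it moves them all. This is because the flow is transitive on the smooth part of each component, and $\eta\mapsto-\eta$ exchanges the components of a reducible fibre.

Choose a small nonzero time and shrink $U\times\mathbb D$. The flow then carries $\Gamma$ to a divisor $\Gamma'$ which is disjoint from $\Gamma$ for $s\ne0$ and does not contain the horizontal component of $\Gamma\cap\{s=0\}$. So the pullback of $\Gamma'$ to a resolution of $\Gamma$ is effective and exceptional over $U\times\mathbb D$. It has nonnegative degree on every exceptional curve, because such a curve maps to a point or a ruling, and rulings move in $Y_i$. By negative definiteness it is zero. Any ruling in $\Gamma$ would also lie in $\Gamma'$, so the claim follows.

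Thus the limit curve contains no ruling over $u=0$. By $(*)$, its divisor contains $r$. Now $(**)$ produces further branch points near $u=0$, a contradiction. ∎

## 6. Curves with one point of tangency

Let $0\le g<p$ and $e=p+1-g$. Let $\mathcal V_g$ be the normalization of the closure in $\mathbb P$ of the loci $V_g$ over $B'$, so that $\mathcal V_0=Z$. Consider a point $(b,D)\in\mathbb P_0$ with
$$D=ex+v_1+\dots+v_g.$$
Assume that these $g+1$ points are distinct, that $D$ is disjoint from $\iota_1D$ and $\iota_2D$, that no $v_j$ lies on $W$, and that $x$ has multiplicity at most one in $W$.

Part (a) below is the tacnode lemma of Caporaso–Harris and Ran (see [CH], [Ch1]), with parameters.

**Lemma 6.1.** *The point $(b,D)$ lies in the image of $\mathcal V_g$. Over a neighbourhood of it, $\mathcal V_g$ is smooth and injects into $\mathbb P$.*

*(a) If $x\notin W$, there are coordinates $(q,\beta,\beta')$ on $\mathcal V_g$, with $\beta'\in\mathbb C^g$, such that $(\epsilon,\beta)$ are coordinates on $B$ and $\epsilon=q^e\cdot$unit. The divisor $q=0$ consists of the nearby points of $\mathbb P_0$ where $D$ keeps an $e$-fold point.*

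*(b) If $x\in W$, there are coordinates $(a,a',\beta)$ with $\epsilon=a^ea'^{\,e-1}\cdot$unit. Near $x$, the divisor $D$ has the form $ex'$ along $a=0$, and the form $(e-1)x'+w$ with $w\in W$ along $a'=0$. Both loci dominate $B_0$.*

*(c) In case (b) with $g=0$, there are coordinates $(\epsilon,\tau,\beta)$ on $B$ with $\tau\equiv\frac p{p+1}a+a'$ modulo $(a,a')^2$. The local monodromy on the $p$ nodes is $\mathfrak S_p$.*

*Proof.* The limit curve is $\sigma_1\cup\sigma_2$, and nearby curves with $\epsilon\ne0$ are smooth away from $x$. Near $x$, the equation of the curve cuts out a smooth surface in $(\xi_1,\xi_2,t)$-space. On it, $\xi_2=\text{unit}\cdot(P_0(t)-\xi_1)$, where $P_0$ defines $D$ when $\epsilon=0$. By (2) and the Morse lemma, the curve is $\eta^2=P_0^2-\epsilon\phi\cdot\text{unit}$.

Apply Weierstrass preparation, translate $t$ and complete the square. The equation becomes
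$$\eta^2=P(t)^2-\epsilon K(t),$$
where $P$ is monic of degree $e$ with no $t^{e-1}$ term, and $\deg K<e$. When $\epsilon=0$, the polynomial $P$ defines $D$ near $x$, and $K\equiv\phi\cdot\text{unit}\pmod P$. Since $\deg A>e-1$, the $e-1$ coefficients of $P$ have independent differentials along the fibres of $\mathbb P\to B$.

For $\epsilon\neq0$, the polynomial $P^2-\epsilon K$ is not a square. The condition for genus $g$ is that it equal $((t-c)^2-4q)H(t)^2$ for some $c,q$ and a monic $H$. Put $t-c=\zeta+\zeta'$ with $\zeta\zeta'=q$. There is a unique polynomial $M(\zeta)=\zeta\prod_{i=1}^{e-1}(\zeta-a_i)$ such that $(\zeta-\zeta')H=M(\zeta)-M(\zeta')$. By uniqueness in completing the square, the condition becomes
$$P=M(\zeta)+M(\zeta'),\qquad\epsilon K=4M(\zeta)M(\zeta')=4q\prod_i\big(q+a_i^2-a_i(t-c)\big).\tag{8}$$
Here $c,q,a_i$ are small, $q\neq0$, and the roots of $K$ are the numbers $c+a_i+q/a_i$ with $a_i\ne0$.

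(a) Here $K(0)\ne0$. So the numbers $\alpha_i=a_i/q$ are close to the reciprocals of the roots of $K$, counting roots at infinity. With $\Pi=\prod(1+q\alpha_i^2-\alpha_i(t-c))$, the second equation in (8) is equivalent to
$$\epsilon K(0)=4q^e\,\Pi(0),\qquad K/K(0)=\Pi/\Pi(0).$$
Take as unknowns $(P,c)$, then $\epsilon$, then the elementary symmetric functions of the $\alpha_i$. At $q=0$, the Jacobian of the system is block triangular and invertible. The implicit function theorem parametrizes all solutions by $q$ and the remaining coordinates of $\mathbb P$. This gives (a).

(b) Now $K=(\tau-t)K^*$, with $\tau$ small and $K^*(0)\ne0$. Varying $W$ shows that $P,\epsilon,\tau$ have independent differentials. If $g\ge1$, moving $x$ shows that $P,\tau$ are already independent along the fibre.

Exactly one root $a=a_i$ has $a'=q/a$ small. Define $\alpha_i$ and $\Pi$ using the other roots. The equations become
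$$\tau=c+a+a',\qquad\epsilon K^*(0)=4a^ea'^{\,e-1}\Pi(0),\qquad K^*/K^*(0)=\Pi/\Pi(0),$$
and the implicit function theorem applies as before. When $aa'=0$, we have $P=(t-c)^{e-1}(t-c-a)$ and $c=-a/e$. This describes the two loci and shows that they dominate $B_0$.

In both cases the parametrization is injective. This is visible on $\epsilon=0$, and elsewhere $P^2-\epsilon K$ determines $c,q,M$. So it is the normalization.

(c) If $g=0$, the locus $P=t^e$ is a section over $B$. Replace $\tau$ by its restriction to this section. The coefficients of $P-t^e$ lie in $(a,a')^2$, and so does $c+a/e$. This gives the formula for $\tau$.

The nodes are the roots of $H$. Rescale $a,a',t-c$ by a common factor tending to zero, and then put $aa'=1$ and $t-c=2\cos\theta$. In the limit, $H=0$ becomes $\varphi=a$, where
$$\varphi=\frac{\sin(p+1)\theta}{\sin p\theta}$$
is a rational function of degree $p$ in $\cos\theta$. Loops avoiding its critical values persist under small perturbations. So it suffices to show that $\varphi$ has monodromy group $\mathfrak S_p$.

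Its zeros and poles are real, simple and interlacing, so its critical points are not real. At a critical point, $\cos(p+1)\theta=\mu\varphi\cos p\theta$ with $\mu=p/(p+1)$. Hence
$$1=\varphi^2(\sin^2p\theta+\mu^2\cos^2p\theta),\qquad\cos\theta=\varphi(\sin^2p\theta+\mu\cos^2p\theta).$$
So the critical value determines the critical point. A degenerate critical point would satisfy $\sin(p+1)\theta=0$, which forces $\theta$ to be real. The monodromy group is therefore transitive and generated by transpositions, so it is $\mathfrak S_p$. ∎

Let $\tilde Z\to Z$ be the normalization of $Z$ in the cover that orders the $p$ nodes.

**Theorem 6.2.** *Both $Z_0$ and $\tilde Z_0$ are connected.*

*Proof.* Consider the pairs $(b,(p+1)x)\in\mathbb P_0$ with $x\notin W\cup R_1\cup R_2$. They form an irreducible variety, since $x$ can be chosen first and determines $A$. By Lemma 6.1(a), its preimage $\Sigma\subset Z_0$ is homeomorphic to it. By Proposition 5.1, every connected component of $Z_0$ meets $\Sigma$. So $Z_0$ is connected.

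It follows that $\mathfrak S_p$ permutes the connected components of $\tilde Z_0$ transitively. By Lemma 6.1(c), it fixes a point of $\tilde Z_0$. ∎

The irreducible components of the normal variety $\tilde Z$ are disjoint, and each meets $\tilde Z_0$. So $\tilde Z$ is irreducible. As the universal Severi variety is smooth over $\mathcal K_p$, this proves **Theorem A(1)**.

## 7. Proof of Theorem B

The case $g=p$ is trivial, so let $1\le g<p$. Let
$$\mathcal V_g\xrightarrow{\ \psi\ }T\longrightarrow B$$
be the Stein factorization. Then $T$ is normal and finite over $B$, and its degree $n$ is the number of components of $V_g(S,L)$ for general $(S,L)$.

The nodes of a nodal curve on a K3 surface can be smoothed independently [DS]. Smoothing the first $g$ nodes of a rational curve therefore defines a rational map from $\tilde Z$ to $T$, which is a finite morphism by normality. By (C1) and (C2) it is surjective. Hence $T_0$ is connected.

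Let $\Sigma_g\subset\mathcal V_g$ be the set of points described in Lemma 6.1(a). Its fibre over *every* $b\in B_0$ is a nonempty open subset of a $\mathbb P^{g-1}$-bundle over $J$. (For $g=1$ we have $v_1=\ell-px$, so only finitely many $x$ are excluded.) Thus $\psi$ is constant on these fibres, and $\psi(\Sigma_g)$ is the image of a holomorphic section $B_0\to T_0$. In particular it is closed.

It is also open in $T_0$. Indeed, the slice $\beta'=0$ in Lemma 6.1(a) is locally finite over $B$, so it maps openly to the normal variety $T$. Its part over $B_0$ lies in $\Sigma_g$.

Therefore $T_0\to B_0$ is bijective, and $n$ is the ramification index of $T$ along $T_0$. So $n$ divides the order of $\epsilon$ along any divisor of $\mathcal V_g$ dominating $B_0$. By Lemma 6.1(b), it divides both $e$ and $e-1$. Hence $n=1$. ∎

## 8. Proof of Theorem A(2)

Fix any $J$. Let $b\in\mathcal A$ be very general subject to $r_1=r_2=0$ and $\ell=(p+1)w_1$. The only integer combinations of the $w_j$ that are torsion are the multiples of $(4p+3)w_1-\sum_{j\ge2}w_j$.

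Suppose $D\in|A|$ is supported on special points. Then $\sum c_jw_j-(p+1)w_1$ is torsion, where $c_j=D(w_j)-D(-w_j)$. Since $|c_1-p-1|<4p+3$, this forces $c_1=p+1$, that is, $D=(p+1)w_1$. By Lemma 6.1, there is a unique point $z_0\in Z$ with this divisor. Lemma 3.1 applies to all other points of $Z$ over $b$.

### A transposition

By Lemma 6.1(c), the Jacobian of $Z\to B$ near $z_0$ is a unit times
$$a^pa'^{\,p-1}\big(p^2a-(p+1)^2a'+\text{higher terms}\big).$$
The last factor defines a divisor of simple ramification. It maps isomorphically onto a smooth divisor germ $B_1\subset B$ of the form $\epsilon=\tau^{2p+1}\cdot$unit.

**Lemma 8.1.** *A small loop around $B_1$ acts on the $N_p$ rational curves as a transposition.*

*Proof.* Let $z\ne z_0$ lie over $b$, and let $\mathcal R$ be a component of the preimage of $B_1$ in the germ $(Z,z)$. We must show that $Z\to B$ is unramified at a general point of $\mathcal R$. An immersed $\mathbb P^1$ in a K3 surface has normal bundle $\mathcal O(-2)$, so it is infinitesimally rigid. It therefore suffices to show that stable maps over general points of $\mathcal R$ are immersions of $\mathbb P^1$.

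Consider the double covers (3) with $A$ fixed and $w_1$ varying, as in §5. Then $(\tau,\epsilon)$ are coordinates on this two-parameter family. So $B_1$ contains such double covers $S$, with $\epsilon\ne0$, arbitrarily close to $b$, but it does not contain the whole family.

Near $S$, the fibre class of $\pi$ stays algebraic exactly along a smooth divisor, which contains the whole family. Hence this class is not algebraic at a general point of $B_1$.

The fibration on $S$ has a singular fibre near each $\pi(w_j)$. It has two more near each of the four branch points of $J\to\mathbb P^1$, at $u\approx\pm\sqrt{-\epsilon F}$. These are $24$ distinct fibres, so all singular fibres are irreducible and nodal.

Take points $f_k\in\hat Z$ over general points of $\mathcal R$ converging to a stable map $f:C\to S$. By properness, $f$ is close to a point $f_*\in\hat Z$ over $z$. We check that $f_k$ has smooth domain and is immersive, for large $k$.

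*Near the bridge of $f_*$*, this follows from Lemma 3.1. Its nodes are smoothed, since $q_i\ne0$. Near them, $\zeta\partial_\zeta\log\xi_1$ is close to $e$. Elsewhere on the bridge, $f_*$ is already immersive.

*Near any other cluster*, $\pi f_*$ has degree one over a disc, and hence so does $\pi f$. Locally, $C$ is therefore a section of $\pi$, possibly with a tree attached that maps onto a nodal fibre. If there is no tree, there is nothing to prove.

A tree lifts to the universal cover of a neighbourhood of that fibre, where it lands in a finite chain of $(-2)$-curves. This chain contracts to a rational singularity, so the base coordinate $u$ extends from a neighbourhood of the chain to the nearby surfaces. On the corresponding part of the domain of $f_k$, the function $u$ has degree one over a disc. That part has no compact component: by stability, there would be one whose class is a positive multiple of the fibre class. Hence $u$ is a coordinate there, and $f_k$ is an immersion. ∎

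### The transpositions act transitively

The transpositions in the monodromy group generate a normal subgroup. Its orbits define a cover of $B'$. Let $\bar Z$ be the normalization of $B$ in this cover, with the finite surjection $\psi:Z\to\bar Z$. A transitive group generated by transpositions is the symmetric group, so it suffices to show that $\bar Z\to B$ has degree one.

By Lemma 8.1, the germ of $\bar Z$ at $\psi(z_0)$ is branched at most along $B_0$. So it is obtained by extracting a root $\epsilon^{1/n}$. Since $\epsilon=a^{p+1}a'^{\,p}\cdot$unit on $Z$, we have $n=1$. Thus $\bar Z\to B$ is étale at $\psi(z_0)$.

Two sheets pass through $z_0$, namely $D=(p+1)x$ and $D=px'+w_1$. The covers $(p+1)x=\ell$ and $px'+w_1=\ell$ of $\mathcal A$ are connected, since one can solve for $\ell$ and $w_{16}$. By the injectivity in Lemma 6.1, the two sheets have degrees $(p+1)^2$ and $p^2$ over $\mathcal A$.

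Their images in $\bar Z\times_B\mathcal A$ are components through the étale point $\psi(z_0)$, so they coincide. The degree of this common image divides both $(p+1)^2$ and $p^2$. It therefore maps isomorphically to $\mathcal A$.

Since $J$ was arbitrary, $\psi$ is constant on the fibres of $\Sigma\to B_0$, where $\Sigma$ is as in the proof of Theorem 6.2. This map is étale. It is also surjective: there are $(p+1)^2\ge25$ solutions of $(p+1)x=\ell$, while $W\cup R_1\cup R_2$ has at most $24$ points.

So $\psi(\Sigma)$ is the image of a section $B_0\to\bar Z_0$, and is closed. It is open because $\Sigma$ is open in $Z_0$ and $\psi$ is an open map. By Theorem 6.2, it is all of $\bar Z_0$. The fibre of $\bar Z$ over $b$ is thus the single étale point $\psi(z_0)$, and the degree is one. ∎

## 9. Proof of Theorem C

As in [CD3] and [BLC], we examine the singularities that occur in codimension one. Here connectedness comes from specializing Theorem B. We use three known facts.

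1. A family of integral curves on $S$ of constant geometric genus has dimension at most $h^0(\omega_C(-\mathrm{Ram}))$. Here $C\to S$ is the normalization of its general member and $\mathrm{Ram}$ is its ramification divisor (Arbarello–Cornalba; see [DS]).
2. If $\operatorname{Pic}S=\mathbb ZL$, the curves in $|L|$ with hyperelliptic normalization move in dimension at most $2$ [KLM, Theorem 5.3 and Remark 5.6].
3. For a polarized family of K3 surfaces over a smooth curve, every component of the space of genus $g$ stable maps of class $L$ has dimension at least $g+1$ [HK, Proposition 2.1].

Put $(S,L)$ in such a family whose general member satisfies Theorem B, and trivialize the bundle of linear systems. Let $\mathcal M$ be the closure, in the space of stable maps, of the normalized genus $g$ curves on the general fibres. Let $\mathcal M_S$ be its fibre at $S$.

Choose a general linear subspace $\Lambda\subset|L|$ of codimension $g-1$. Since $g\ge4$, facts 1 and 2 show that every curve of genus at most $g$ in $\Lambda$ has non-hyperelliptic normalization. Moreover, it either has genus $g$ and $\deg\mathrm{Ram}\le1$, or has genus $g-1$ and is immersed.

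In the second case, a genus $g$ stable map onto the curve is obtained from the normalization $\tilde C$ by gluing two points or by attaching a contracted tail of genus one. A tail cannot occur in $\mathcal M_S$. Indeed, contracting it in a smoothing family would give a reduced curve of arithmetic genus $g$, mapping to $S$, whose normalization $\tilde C$ is bijective and unramified. That normalization would be an isomorphism, which is absurd.

At each remaining map $f:C\to S$, the obstruction space is dual to
$$H^0\big(\ker(f^*\Omega_S\to\Omega_C)\otimes\omega_C\big).$$
If $C$ is smooth, this is $H^0(\mathcal O_C(\mathrm{Ram}))$. If $C$ is obtained by gluing $y,y'\in\tilde C$, it embeds in $H^0(\mathcal O_{\tilde C}(y+y'))$. In both cases it has dimension at most one. The Zariski tangent space to the space of stable maps to $S$ therefore has dimension at most $g$. By fact 3, the relative space of stable maps is smooth over the base at $f$. The same argument at a general point shows that every component of $V_g(S,L)$ gives a component of $\mathcal M_S$.

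Now consider the preimage of $\Lambda$ in $\mathcal M$. Its general fibre is irreducible, by Theorem B and Bertini's theorem. Its fibre at $S$ has dimension one, while all its components have dimension at least two. So the fibre at $S$ is a limit of irreducible curves, and is connected.

This connected curve lies in the smooth locus of $\mathcal M_S$ and meets the component corresponding to each component of $V_g(S,L)$. Hence there is only one such component. ∎
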